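\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\mdim}{\operatorname{mdim}}
\newcommand{\rc}{\operatorname{rc}}
\newcommand{\Aff}{\operatorname{Aff}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\cT}{\mathcal T}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cU}{\mathcal U}
\newcommand{\E}{\mathbb E}

\begin{document}

\title[Spaces of ergodic measures]{Spaces of ergodic measures, mean dimension and the classifiability of crossed products}
\author{Claude}
\date{Autonomous unpublished manuscript}

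\begin{abstract}
Let $G$ be a countably infinite amenable group. We show that every Polish space which is not $\sigma$-compact is the space of ergodic measures of a minimal free $G$-action with any prescribed mean dimension. In particular, a minimal homeomorphism whose ergodic measures form a zero-dimensional space can have a crossed product that is not $\mathcal Z$-stable. In the other direction we introduce a class of Choquet simplices, called tame, and prove that an action with the uniform Rokhlin property and a tame simplex of invariant measures has the small boundary property. Simplices with $\sigma$-compact boundary are tame, and every nonempty Polish space is the boundary of a tame simplex. For abelian groups this determines exactly which spaces of ergodic measures force the crossed product to be classifiable.
\end{abstract}

\maketitle

\section{Introduction}

Let $\alpha\colon G\curvearrowright X$ be a minimal free action of a countably infinite amenable group on a compact metrizable space. The crossed product $C(X)\rtimes_rG$ is simple and nuclear and satisfies the UCT, so it falls under the Elliott classification exactly when it is $\mathcal Z$-stable. Kerr \cite{Kerr} showed that this is the case if $\alpha$ is almost finite. Kerr and Szab\'o \cite{KS} then split almost finiteness into dynamical comparison and the small boundary property. Comparison is now known in great generality \cite{GL,Nar}. The small boundary property fails whenever the mean dimension is positive, and Giol and Kerr \cite{GK} used such actions to produce crossed products that are not $\mathcal Z$-stable. By recent work of OpenAI \cite{OAI} and of Elliott and Niu \cite{EN2}, positive mean dimension always has this effect if $\alpha$ has the uniform Rokhlin property.

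The simplex $M_G(X)$ of invariant probability measures is the tracial part of the Elliott invariant. It is therefore natural to ask when this simplex, or just its space $E_G(X)$ of ergodic measures, guarantees small boundaries. For $G=\mathbb Z$ it suffices that $E_G(X)$ be countable \cite{SW,LW}. For general $G$, Ma \cite{Ma} proved that it suffices that $E_G(X)$ be compact and zero-dimensional, and Kerr, Kopsacheilis and Petrakos \cite{KKP} replaced zero-dimensional by finite-dimensional. Elliott and Niu \cite{EN1} showed that compactness alone is enough in the presence of the uniform Rokhlin property.

The standard examples of positive mean dimension lie at the opposite extreme. They are modelled on full shifts, whose invariant measures form the Poulsen simplex, and the same simplex appears for Villadsen algebras \cite{ELN}. Its boundary is homeomorphic to $\ell^2$ \cite{LOS}. One might thus expect that positive mean dimension makes $E_G(X)$ infinite-dimensional, and that compactness could be dropped from the theorems of \cite{Ma,KKP}. Our first theorem shows that this is false.

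\begin{theorem}\label{A}
Let $G$ be a countably infinite amenable group and let $r\in[0,\infty]$.
\begin{enumerate}[label=(\roman*)]
\item There is a simplex $K_0$ with zero-dimensional extreme boundary such that every metrizable simplex having $K_0$ as a closed face is affinely homeomorphic to $M_G(X)$ for a minimal free action with mean dimension $r$.
\item Every Polish space that is not $\sigma$-compact is homeomorphic to $E_G(X)$ for a minimal free action with mean dimension $r$.
\end{enumerate}
In both cases $C(X)\rtimes_rG$ can be taken to have radius of comparison $r/2$.
\end{theorem}

The second theorem is a positive criterion which uses the affine structure of $M_G(X)$. Roughly, a set of ergodic measures is harmless if its non-ergodic limit points decompose over a set already known to be harmless. We call a simplex \emph{tame} if transfinite iteration of this rule, together with countable unions, exhausts its boundary (Definition \ref{tame}).

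\begin{theorem}\label{B}
If $\alpha$ has the uniform Rokhlin property and $M_G(X)$ is tame, then $\alpha$ has the small boundary property. Every simplex with $\sigma$-compact extreme boundary is tame, and every nonempty Polish space is the extreme boundary of a tame simplex.
\end{theorem}

The $\sigma$-compact case is only a short step beyond \cite{EN1}. The point of the criterion is that it applies to simplices with arbitrarily complicated boundary, $\ell^2$ included. For abelian groups the two theorems settle what the space of ergodic measures says about classifiability.

\begin{corollary}\label{C}
Let $G$ be a countably infinite abelian group and $E$ a nonempty Polish space.
\begin{enumerate}[label=(\roman*)]
\item All minimal free actions with $E_G(X)\cong E$ have classifiable crossed product if and only if $E$ is $\sigma$-compact.
\item There is a simplex $K$ with extreme boundary $E$ such that minimal free actions with $M_G(X)\cong K$ exist and all have classifiable crossed product.
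\end{enumerate}
\end{corollary}

Two questions remain open. We do not characterize the simplices that force the small boundary property: Theorems \ref{A} and \ref{B} bound this class from the two sides. Nor do we remove the uniform Rokhlin property from Theorem \ref{B}. Theorem \ref{A} needs no such hypothesis.

The main new ingredient is Lemma \ref{label}. It attaches labels to a system which depend continuously on its coordinates, so that no mean dimension is lost, and which nevertheless disconnect the ergodic measures. The remaining steps adapt known methods. These are Haydon's construction of a simplex with prescribed boundary \cite{Hay}, the approximation of simplices due to Lazar and Lindenstrauss \cite{LL}, and the Toeplitz-type constructions of minimal systems in \cite{Dow,LW}.

Section 2 fixes notation and introduces block systems. Section 3 proves the criterion. Section 4 constructs $K_0$, and Section 5 prescribes the ergodic measures and builds the minimal actions. Section 6 treats the crossed products.

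\section{Preliminaries}

Throughout, $G$ is a countably infinite amenable group acting on compact metrizable spaces. We write $M(Z)$ for the Borel probability measures on $Z$ and $\mu(f)$ for $\int f\,d\mu$. A \emph{simplex} is a metrizable Choquet simplex $K$. Its extreme boundary $\partial K$ is Polish, and each point of $K$ is the barycentre of a unique probability measure on $\partial K$. The point is \emph{carried} by $A\subset\partial K$ if $A$ contains a Borel set of full measure.

A finite set $S\subset G$ is \emph{$(F,\epsilon)$-invariant} if $Fs\subset S$ for at least $(1-\epsilon)|S|$ elements $s\in S$. A \emph{tower} $(S,V)$ has pairwise disjoint levels $sV$, $s\in S$. A \emph{castle} is a finite family of disjoint towers.

\begin{definition}
An action has the \emph{small boundary property} if $X$ has a base of open sets whose boundaries are null for all $\mu\in M_G(X)$. It has the \emph{uniform Rokhlin property} \cite{Niu} if for all $F$ and $\epsilon$ there is an open castle with $(F,\epsilon)$-invariant shapes whose complement has measure less than $\epsilon$ for all $\mu\in M_G(X)$.
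\end{definition}

For a finite open cover $\cU$, let $\mathcal D(\cU)$ be the least order of an open refinement, and put $\cU^F=\bigvee_{g\in F}g^{-1}\cU$. The \emph{mean dimension} is $\mdim X=\sup_\cU\lim\mathcal D(\cU^F)/|F|$, the limit being taken along any F\o lner sequence.

We now fix a base for our constructions. Frej and Huczek \cite{FH} proved that every closed face of the simplex of a free zero-dimensional $G$-action is the whole simplex of another free zero-dimensional action. Apply this to one ergodic measure and pass to a minimal subset. We obtain a minimal free action on a Cantor set $Y$ with a unique invariant measure $\nu$. For $G=\mathbb Z^d$ one may take an odometer.

This action is almost finite \cite{GL}, so $Y$ is partitioned by clopen castles with arbitrarily invariant shapes \cite[Theorem 10.2]{Kerr}. Such castles can be nested. Given one, take a far more invariant one, and replace each of its columns by the union of those columns of the first whose base points it contains. Hence there are clopen castles $\cT_1,\cT_2,\dots$ partitioning $Y$, with towers $T=(S_T,V_T)$, such that:
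\begin{itemize}
\item the shapes in $\cT_n$ contain $e$ and become arbitrarily invariant as $n\to\infty$, and the levels have diameter at most $1/n$;
\item each $T\in\cT_n$, $n\ge2$, has a list of \emph{children} $T_j\in\cT_{n-1}$, with elements $g_j$ such that $S_T=\bigsqcup_jS_{T_j}g_j$ and $g_jV_T\subset V_{T_j}$;
\item the \emph{weights} $w_j=|S_{T_j}|/|S_T|$ are at most $2^{-n}$.
\end{itemize}
The same tower may occur as several children. If $gy\in V_T$ with $T\in\cT_n$, we call $S_Tg$ an \emph{$n$-tile} of $y$, of type $T$. By unique ergodicity, the total weight of the descendants of type $T$ in a tower of $\cT_N$ tends to $\nu(S_TV_T)>0$, uniformly as $N\to\infty$.

\begin{definition}
A \emph{block system} $B$ consists of nonempty compact metrizable spaces $B_T$ and continuous \emph{child maps} $c_j\colon B_T\to B_{T_j}$. Put $B_n=\bigsqcup_{T\in\cT_n}B_T$. Define $P_n\colon C(B_n)\to C(B_{n+1})$ by $P_nf=\sum_jw_j\,f\circ c_j$, and let $P_{n,N}=P_{N-1}\cdots P_n$. Set
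\[
K(B)=\Big\{(\mu_n)\in\prod_nM(B_n):\mu_n=\mu_{n+1}\circ P_n\Big\}.
\]
\end{definition}

Let $G$ act on $\Omega(B)=Y\times\prod_nB_n^G$ by the given action on $Y$ and by $(hx_n)(g)=x_n(gh)$. Let $X(B)$ be the closed invariant set of points $(y,(x_n))$ satisfying two conditions. On each $n$-tile of $y$ of type $T$, the function $x_n$ has a constant value $b\in B_T$. On the $j$th child of that tile, $x_{n-1}$ has the value $c_j(b)$. We write $b_n$ for the function $x_n(e)$ on $X(B)$.

\begin{lemma}\label{measures}
Sending $\mu$ to the sequence of distributions of the $b_n$ is an affine homeomorphism $M_G(X(B))\to K(B)$.
\end{lemma}

\begin{proof}
By invariance, given $b_N$, the level of the tower containing $y$ is uniformly distributed. So the map takes values in $K(B)$, and it is continuous and affine.

For a finite set $F$ and large $N$, the $N$-tile containing $e$ contains $F$ outside a set of uniformly small measure. There a given continuous function is nearly determined by $b_N$ and the level containing $y$. Thus the map is injective.

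Let $(\mu_n)\in K(B)$. Then $\mu_N(B_T)=\nu(S_TV_T)$ for $T\in\cT_N$, by unique ergodicity. Choose $y$ according to $\nu$ and fill its $N$-tiles independently, using the normalized restrictions of $\mu_N$. Define $x_n$ for $n<N$ by the child maps, and let $x_n$ be a fixed constant for $n>N$. This gives invariant measures on $\Omega(B)$. Any limit point as $N\to\infty$ lives on $X(B)$ and maps to $(\mu_n)$.
\end{proof}

We identify these two simplices. For $f\in L^1(\mu)$, let $\E_Nf(x)$ be the average of $f(gx)$ over $g$ in the $N$-tile containing $e$. The $\E_N$ are conditional expectations onto decreasing $\sigma$-algebras, and $\lim_N\E_Nf$ is $G$-invariant by the F\o lner property. Hence
\begin{equation}\label{erg}
\E_N(f\circ b_n)=(P_{n,N}f)\circ b_N,\qquad\text{and}\qquad \E_Nf\to\mu(f)\text{ in }L^1(\mu)\text{ for ergodic }\mu .
\end{equation}

The last lemma of this section is a standard use of Lazar's selection theorem \cite{Laz}. That theorem concerns a lower semicontinuous affine map from a simplex to the nonempty closed convex subsets of a Banach space. It says that any continuous affine selection on a closed face extends to one on the whole simplex.

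\begin{lemma}\label{lazar}
Let $K\subset\ell^2$ be a simplex, $K_0$ a closed face and $\epsilon>0$. There are a finite set $A\subset\partial K\setminus K_0$ and a continuous affine map $\rho\colon K\to\conv(K_0\cup A)$ which fixes $K_0$ pointwise and moves no point by more than $\epsilon$.
\end{lemma}

\begin{proof}
Choose $A$ so that $\conv(K_0\cup A)$ is $\epsilon/2$-dense in $K$. Apply the selection theorem to the map sending $p$ to the closure of $\{q\in\conv(K_0\cup A):\|q-p\|<\epsilon\}$.
\end{proof}

\section{Tame simplices and the small boundary property}

\begin{definition}\label{tame}
For a simplex $K$, let $\mathcal I(K)$ be the smallest family of subsets of $\partial K$ which contains $\emptyset$, is closed under subsets and countable unions, and obeys the following rule.
\begin{enumerate}[label=(T)]
\item If $A\subset\partial K$, $A'\in\mathcal I(K)$, and every non-extreme point of the closure $\overline A\subset K$ is carried by $A'$, then $A\in\mathcal I(K)$.
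\end{enumerate}
We call $K$ \emph{tame} if $\partial K\in\mathcal I(K)$.
\end{definition}

Taking $A'=\emptyset$ shows that compact subsets of $\partial K$ belong to $\mathcal I(K)$. So $K$ is tame whenever $\partial K$ is $\sigma$-compact.

The uniform Rokhlin property enters only through the next lemma. It plays the role of the divisibility property in \cite{EN1}.

\begin{lemma}\label{partition}
Suppose $\alpha$ has the uniform Rokhlin property, and let $m\ge1$. There are pairwise disjoint closed sets $D^n_1,\dots,D^n_m\subset X$, for each $n\ge1$, with the following properties. We have $\mu(D_l^n)\le1/m$ for all $\mu\in M_G(X)$. As $n\to\infty$, we have $\mu(\bigcup_lD_l^n)\to1$ and $\mu(gD_l^n\triangle D_l^n)\to0$ for each $g\in G$, uniformly in $\mu$.
\end{lemma}

\begin{proof}
Fix $F$ and $\epsilon$. By the Ornstein--Weiss quasitiling theorem \cite{KL}, every sufficiently invariant set $S$ contains disjoint $(F,\epsilon)$-invariant sets of bounded size which cover all but $\epsilon|S|$ of its points. Grouping these gives disjoint $(F,\epsilon)$-invariant sets $S_1,\dots,S_m\subset S$ with $|S_l|\le|S|/m$ which cover all but $2\epsilon|S|$ points.

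Take a castle $\{(S_i,V_i)\}$ with such shapes and with complement of measure less than $\epsilon$. By compactness of $M_G(X)$, the last condition survives when the $V_i$ are shrunk to suitable closed sets $V_i'$. Put $D_l=\bigcup_iS_{i,l}V_i'$, and let $F$ grow and $\epsilon$ tend to $0$.
\end{proof}

\begin{theorem}\label{criterion}
If $\alpha$ has the uniform Rokhlin property and $M_G(X)$ is tame, then $\alpha$ has the small boundary property.
\end{theorem}

\begin{proof}
Call $A\subset E_G(X)$ \emph{negligible} if a residual set of $h\in C(X,\mathbb R)$ satisfies $\mu(\{h=0\})=0$ for all $\mu\in A$. Negligible sets are closed under subsets and countable unions. We check that they obey (T).

Let $A'$ be negligible and carry every non-ergodic point of $\overline A$. The function $(h,\mu)\mapsto\mu(\{h=0\})$ is upper semicontinuous. Hence the set
\[
O_\epsilon=\{h:\mu(\{h=0\})<\epsilon\text{ for all }\mu\in\overline A\}
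\]
is open, and it suffices to show that it is dense for each $\epsilon>0$.

Fix $f\in C(X,\mathbb R)$, $\delta>0$ and $m>1/\epsilon$. By perturbing $m$ distinct constant translates of $f$, we find $h_1,\dots,h_m$ within $\delta$ of $f$ whose zero sets $Z_l$ are pairwise disjoint and null for all measures in $A'$. Take the sets $D_l^n$ of Lemma \ref{partition}. By Tietze's theorem there is $h^{(n)}$ within $\delta$ of $f$ which equals $h_l$ on $D_l^n$ for each $l$. We claim that some $h^{(n)}$ lies in $O_\epsilon$.

If not, there are $\mu^{(n)}\in\overline A$ with $\mu^{(n)}(\{h^{(n)}=0\})\ge\epsilon$. Along a subsequence, the restriction of $\mu^{(n)}$ to $D_l^n$ converges weak* to a measure $\lambda_l$. Each $\lambda_l$ is invariant and has mass at most $1/m$, and $\mu=\sum_l\lambda_l=\lim\mu^{(n)}$ lies in $\overline A$. Since the $Z_l$ are closed,
\[
\epsilon\le\sum_l\lambda_l(Z_l).
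\]
If $\mu$ is ergodic, then $\lambda_l\le\mu/m$, and the sum is at most $1/m$ because the $Z_l$ are disjoint. Otherwise $\mu$ is carried by $A'$, and the sum is $0$. Both cases are impossible, which proves the claim.

Therefore $E_G(X)$ is negligible. By ergodic decomposition, a dense set of functions $h$ have zero sets that are null for every invariant measure. The sets $\{h>0\}$ for such $h$ form a base as required.
\end{proof}

\section{Disconnecting the ergodic measures}

Let $\zeta=e^{\pi i/3}$ and $U=\{\zeta^k:0\le k\le5\}$. Call $u\in U$ \emph{even} if $u^3=1$ and \emph{odd} if $u^3=-1$. Our labels will lie in the compact convex set
\[
\Lambda=\Big\{(p_u,q_u)_{u\in U}:0\le q_u\le p_u,\ \sum_up_u=1\Big\}\subset\mathbb R^{12}.
\]
For $s\in[0,1]$ let $[u,s]$ be the label with $p_u=1$ and $q_u=s$. Such labels are called \emph{pure}, with \emph{direction} $u$. Every label has the form $\sum_up_u[u,s_u]$.

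The idea of the next lemma is as follows. A pure label determines a point on one of six rays in $\mathbb C$. This point evolves as a martingale when we pass from a block to its children. In certain regions it is forced to jump to other rays. A convergent martingale must eventually avoid those regions, and what is left is disconnected.

\begin{lemma}\label{label}
Let $B$ be a block system and let $t\in C(B_{n_0})$ be nonnegative. For every sufficiently large $n_1$ there are a block system $B'$ and a continuous function $\Psi\colon K(B')\to\mathbb R$ with the following properties.
\begin{enumerate}[label=(\roman*)]
\item For $T\in\cT_n$, we have $B'_T=B_T$ if $n<n_1$ and $B'_T=B_T\times\Lambda$ if $n\ge n_1$. The child maps of $B'$ lift those of $B$.
\item $\Psi$ has no zero on $\partial K(B')$.
\item For $\mu\in\partial K(B')$, we have $\Psi(\mu)>0$ if $\mu_{n_0}(t)<1/2$, and $\Psi(\mu)<0$ if $\mu_{n_0}(t)>5$.
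\end{enumerate}
\end{lemma}

\begin{proof}
For $b\in B_n$ with $n>n_0$, put $t(b)=(P_{n_0,n}t)(b)$. Define functions on $[0,\infty)$ by
\[
\begin{array}{lll}
a_u(x)=\max(4,x),& \underline a_u(x)=\max(1,x)&\text{for $u$ even},\\
a_u(x)=\max(2,2x),& \underline a_u(x)=2&\text{for $u$ odd}.
\end{array}
\]
They are convex and satisfy $1\le\underline a_u\le\min(a_u,\tfrac12a_{-u})$. Moreover $\underline a_u=a_u$ on $[4,\infty)$ for even $u$, and on $[0,1]$ for odd $u$. For $\xi\in\Lambda$ put
\[
z(x,\xi)=\sum_uq_u\,a_u(x)\,u\in\mathbb C .
\]
This is affine in $\xi$. Let $C$ be a bound for $|z|$ on $[0,\|t\|]\times\Lambda$.

Let $\Sigma_u\subset[0,\infty)\times[0,1]$ be the closed set of pairs $(x,s)$ for which one of the following holds: $s\,a_u(x)\le1/2$; or $u$ is even and $x\ge5$; or $u$ is odd and $x\le1/2$. The inequality $s\,a_u(x)\le\underline a_u(x)$ holds on a neighbourhood of $\Sigma_u$. So there are continuous functions $\kappa_u,\lambda_u\colon[0,\infty)\times[0,1]\to[0,1]$ such that
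\[
\kappa_u=1\text{ on }\Sigma_u,\qquad\lambda_u=1\text{ where }\kappa_u>0,\qquad s\,a_u(x)\le\underline a_u(x)\text{ where }\lambda_u>0 .
\]

\emph{The child maps.} At level $n_1$ the child maps forget the label. Let $b\in B_T$ be at a level $n>n_1$, and put $x=t(b)$. Cut $[0,1]$ into consecutive intervals $I_j$ of lengths $w_j$. Let $\tau$ be the step function equal to $t(c_j(b))$ on $I_j$, so that $\int_0^1\tau=x$. For each $\xi\in\Lambda$ we will define a function $\ell_\xi\colon[0,1]\to\Lambda$ with pure values, and then set
\[
c_j(b,\xi)=\Big(c_j(b),\ \frac1{w_j}\int_{I_j}\ell_\xi\Big).
\]

First let $\xi=[u,s]$, and write $\kappa=\kappa_u(x,s)$ and $\lambda=\lambda_u(x,s)$. Put
\[
\varphi=s\,a_u(x)\left((1-\lambda)\frac{a_u\circ\tau}{\int_0^1a_u\circ\tau}+\lambda\frac{\underline a_u\circ\tau}{\int_0^1\underline a_u\circ\tau}\right).
\]
Then $\int_0^1\varphi=s\,a_u(x)$. Jensen's inequality gives $\varphi\le a_u\circ\tau$, and also $\varphi\le\underline a_u\circ\tau$ when $\lambda=1$. On $(\kappa,1]$ let $\ell_\xi=[u,\varphi/(a_u\circ\tau)]$.

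If $\kappa>0$, then $\lambda=1$, and so
\[
\beta=\int_0^\kappa\varphi\Big/\int_0^\kappa a_{-u}\circ\tau\ \in[0,\tfrac12].
\]
Cut $[0,\kappa]$ into three consecutive intervals carrying the fractions $\frac{1+\beta}3$, $\frac{1+\beta}3$ and $\frac{1-2\beta}3$ of the measure with density $a_{-u}\circ\tau$. On these let $\ell_\xi$ be $[\zeta u,1]$, $[\bar\zeta u,1]$ and $[-u,1]$ respectively. All three directions have the parity of $-u$, and
\[
\tfrac{1+\beta}3\zeta u+\tfrac{1+\beta}3\bar\zeta u-\tfrac{1-2\beta}3u=\beta u .
\]
Hence $\int_0^1z(\tau,\ell_\xi)=u\int_0^1\varphi$. In other words,
\begin{equation}\label{mart}
\sum_jw_j\,z(c_j(b,\xi))=z(b,\xi)\qquad\text{for pure }\xi,
\end{equation}
where $z(b,\xi)$ abbreviates $z(t(b),\xi)$.

For general $\xi=\sum_up_u[u,s_u]$, cut $[0,1]$ into six consecutive intervals of lengths $p_u$, in a fixed order. On the interval belonging to $u$, let $\ell_\xi$ agree with $\ell_{[u,s_u]}$.

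The densities above are bounded and bounded away from zero. So $\ell_{[u,s]}$ depends continuously in $L^1$ on $(b,s)$, also at $\kappa=0$. It follows that $\ell_\xi$ depends continuously in $L^1$ on $(b,\xi)$, and the child maps are continuous. The direction of $\ell_\xi$ changes at most $5+6\cdot3=23$ times. Thus at most $23$ children of any block have a non-pure label.

\emph{The ergodic measures.} Let $\mu\in\partial K(B')$. For $n\ge n_1$, let $t_n$, $\xi_n$ and $z_n$ be the value of $t$, the label and the value of $z$ at the block $b_n$. By the last remark, $\xi_n$ is non-pure with probability at most $23\cdot2^{-n-1}$. So \eqref{mart} gives $\|\E_{n+1}z_n-z_{n+1}\|_1\le46C\,2^{-n-2}$, and therefore
\[
\|\E_Nz_n-z_N\|_1\le23C\,2^{-n}\qquad(N>n).
\]
By \eqref{erg}, $z_N$ converges in $L^1$ to a constant $z_\infty$, and $|z_\infty-\mu(z_{n_1})|\le23C\,2^{-n_1}$. We take $n_1$ so large that this bound is less than $1/4$. Also $t_N\to\mu_{n_0}(t)$ in $L^1$.

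Suppose that $\xi_{n+1}=[u,s]$ with $(t_{n+1},s)\in\Sigma_u$. Then $\kappa=1$. So $\xi_n$ is either non-pure or equal to $[u',1]$ with $u'\in\{\zeta u,\bar\zeta u,-u\}$. In the second case $|z_n|\ge2$, and so $|z_n-z_{n+1}|\ge\sqrt3$. Both alternatives have probability tending to $0$. Hence, with probability tending to $1$, we have $\xi_n=[u,s]$ with $(t_n,s)\notin\Sigma_u$.

Passing to the limit, we find $u\in U$ with $z_\infty\in[\frac12,\infty)\,u$, such that $\mu_{n_0}(t)\le5$ if $u$ is even and $\mu_{n_0}(t)\ge\frac12$ if $u$ is odd. As $|z_\infty-\mu(z_{n_1})|<|z_\infty|/2$, the number $\mu(z_{n_1})$ makes an angle less than $\pi/6$ with $u$. Therefore
\[
\Psi(\mu)=\operatorname{Re}\big(\mu(z_{n_1})^3\big)
\]
is nonzero and has the sign of $u^3$. This proves (ii) and (iii).
\end{proof}

Fix $r\in[0,\infty]$. For $T\in\cT_n$ put $d(T)=\lfloor r|S_T|\rfloor$ if $r<\infty$, and $d(T)=n|S_T|$ if $r=\infty$. Then $d(T)\ge\sum_jd(T_j)$.

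\begin{definition}
An \emph{$r$-system} is a block system with $B_T=[0,1]^{d(T)}\times\Lambda^{l(n)}$ for $T\in\cT_n$, where $l(n)\le n$, in which the following holds. The first $d(T)$ coordinates are called \emph{inputs}, and the inputs of the children of a block are read off from fixed, pairwise disjoint sets of its own inputs.
\end{definition}

\begin{proposition}\label{zero}
There is an $r$-system $B$ such that $\partial K(B)$ is zero-dimensional.
\end{proposition}

\begin{proof}
Start with an $r$-system with $l(n)=0$, and apply Lemma \ref{label} repeatedly. Let the $i$th application introduce its label at a level which is at least $i$ and larger than all previous ones. The levels below $i$ are then final before the $i$th step, and in the limit we obtain an $r$-system $B$. By bookkeeping we may arrange that the functions $t$ used include a dense subset of $C(B_n)_+$ for every $n$.

Forgetting the later labels is an equivariant map, so it sends ergodic measures to ergodic measures. Thus each step yields a clopen subset $\{\Psi>0\}$ of $\partial K(B)$.

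Let $\mu\in\partial K(B)$. A basic neighbourhood of $\mu$ has the form
\[
O=\{\mu':|\mu'_n(f)-\mu_n(f)|<\eta\text{ for all }f\in\cF\}
\]
with $\cF\subset C(B_n)$ finite. Put $t=\frac6\eta\max_{f\in\cF}|P_{n,N}f-\mu_n(f)|\in C(B_N)$. Then $\mu'_N(t)\ge6$ for all $\mu'\notin O$. By \eqref{erg}, $\mu_N(t)<1/4$ if $N$ is large. Some step used a function within $1/4$ of $t$. Its clopen set contains $\mu$ and lies in $O$.
\end{proof}

\section{Prescribing the ergodic measures}

We first prove a relative version of Haydon's theorem \cite{Hay}.

\begin{proposition}\label{haydon}
Let $K_0$ be a simplex, and identify $E_0=\partial K_0$ homeomorphically with a closed subset of a Polish space $E$. Then there is a simplex $K$ which has $K_0$ as a closed face and satisfies $\partial K\cong E$. If $K_0$ is a point, then $K$ is tame.
\end{proposition}

\begin{proof}
By Dugundji's theorem, the inclusion $E_0\to K_0$ extends continuously to $E$. Choose a metric compactification $L$ of $E$, of diameter at most $1$, to which it extends further as a continuous map $\theta\colon L\to K_0$. Let $F_0$ be the closure of $E_0$ in $L$, so that $F_0\cap E=E_0$. If $z\in F_0$ and $\theta(z)\in E_0$, then $z=\theta(z)$, because points of $E_0$ tending to $z$ also tend to $\theta(z)$. Thus $\theta(z)$ is not extreme for $z\in F_0\setminus E$. Choose compact sets $F_0\subset F_1\subset\cdots$ with union $F_0\cup(L\setminus E)$.

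For $j\ge1$ we will choose $\delta_j\in(0,2^{-j}]$. Given $\delta_j$, take a locally finite partition of unity $(\psi_k)$ on $L\setminus F_{j-1}$ such that each set $W_k=\{\psi_k>0\}$ is nonempty and has diameter at most $\delta_j\dist(W_k,F_{j-1})$. Let $\sigma_k$ be the uniform measure on two points of $E\cap W_k$, which are distinct unless $W_k$ is a singleton. Put $\eta_j(z)=\sum_k\psi_k(z)\sigma_k$. The chosen points form a countable set $C_j\subset E\setminus E_0$ which is closed in $L\setminus F_{j-1}$. If $z\in F_j\setminus F_{j-1}$, then $\eta_j(z)$ is not a point mass.

Define closed subspaces of $C(L,\mathbb R)$ by
\begin{align*}
\cH_0&=\{f:f=a\circ\theta\text{ on }F_0\text{ for some }a\in\Aff(K_0)\},\\
\cH_j&=\{f\in\cH_{j-1}:f(z)=\eta_j(z)(f)\text{ for all }z\in F_j\setminus F_{j-1}\},
\end{align*}
and let $\cH=\bigcap_j\cH_j$.

For $n\ge1$ choose a continuous function $\chi_{j,n}\colon L\setminus F_{j-1}\to[0,1]$ which equals $1$ on $F_j\setminus F_{j-1}$, and which vanishes on $C_1\cup\dots\cup C_j$ and at distance at least $1/n$ from $F_j$. Put $R_{j,n}f=f$ on $F_{j-1}$, and elsewhere
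\[
R_{j,n}f(z)=(1-\chi_{j,n}(z))f(z)+\chi_{j,n}(z)\,\eta_j(z)(f).
\]
Then $R_{j,n}$ is a contraction of $C(L,\mathbb R)$. It does not change values on $F_{j-1}\cup C_1\cup\dots\cup C_j$, so it maps $\cH_{j-1}$ into $\cH_j$.

Fix a dense sequence $(f^i)$ in $\cH_0$. We choose $\delta_j$ so that the finitely many functions $R_{j-1,n}\cdots R_{1,n}f^i$ with $i,n\le j$ vary by at most $2^{-j}$ on sets of diameter $\delta_j$. Then, for $n\ge i$, the uniform limit
\[
f^{i,n}=\lim_jR_{j,n}\cdots R_{1,n}f^i
\]
exists and lies in $\cH$. It has norm at most $\|f^i\|$, agrees with $f^i$ on $F_0$, and is within $2^{-n}$ of $R_{n,n}\cdots R_{1,n}f^i$.

We claim that $f^{i,n}(z)\to f^i(z)$ as $n\to\infty$, for every $z\in E\setminus E_0$. Fix $J<n$. The value $R_{n,n}\cdots R_{1,n}f^i(z)$ is an average of values of $R_{J,n}\cdots R_{1,n}f^i$ at points reached from $z$ by jumps indexed by $j=n,\dots,J+1$. The $j$th jump has length at most $2^{-j}$ times the current distance to $F_J$. So these points are within $2^{-J}$ of $z$, and their distance to $F_J$ is at least $\frac14\dist(z,F_J)>0$. For large $n$, the functions $\chi_{1,n},\dots,\chi_{J,n}$ vanish at all of them. There $R_{J,n}\cdots R_{1,n}f^i=f^i$, and the claim follows.

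By dominated convergence, two probability measures on $E$ that agree on $\cH$ agree on $\cH_0$. The functions vanishing on $F_0$ then show that they agree on $E\setminus E_0$. The functions $a\circ\theta$ show that they agree on $E_0$, since $K_0$ is a simplex.

Let $K$ be the state space of $\cH$, and let $\iota\colon L\to K$ be evaluation. Every state is given by a probability measure on $L$. We may move this measure onto $E$, replacing $z\in F_j\setminus F_{j-1}$ by $\eta_j(z)$ and $z\in F_0$ by the representing measure of $\theta(z)$. So the probability measures on $E$ are in affine bijection with $K$. Hence $K$ is a simplex and $\iota$ maps $E$ bijectively onto $\partial K$. The points of $L\setminus E$ are not represented by point masses, so $\iota^{-1}(\partial K)=E$. Since $\iota$ is a closed map, it restricts to a homeomorphism $E\to\partial K$.

Restriction to $F_0$ gives a map $\cH\to\Aff(K_0)$ with dense range. Its dual embeds $K_0$ in $K$ as the set of points carried by $E_0$, which is a face. Finally, if $K_0$ is a point, then every non-extreme point of $\overline{\partial K}\subset\iota(L)$ is carried by the countable set $\bigcup_jC_j$. So $K$ is tame.
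\end{proof}

\begin{proposition}\label{realize}
Let $B$ be an $r$-system and let $K$ be a simplex having $K_0=K(B)$ as a closed face. Then there is a minimal extension $X$ of $Y$ with $M_G(X)\cong K$ and $\mdim X=r$.
\end{proposition}

\begin{proof}
\emph{A block system for $K$.} Embed $K$ affinely in $\ell^2$. We will choose levels $n_1<n_2<\cdots$, together with finite sets $A_i$ and maps $\rho_i$ as in Lemma \ref{lazar}. We then build a block system $D$ over the castles $\cT_{n_i}$, with $D_T=B_T\sqcup A_i$ for $T\in\cT_{n_i}$. We index its levels and tiles by $i$, and write $Q_i$ and $Q_{l,i}$ for its operators.

The face $\conv(K_0\cup A_i)$ is the direct convex sum of $K_0$ and the points of $A_i$. So there is a continuous affine map $\tau_i$ from it to $M(D_i)$ with two properties. It sends $\mu\in K_0$ to $\mu_{n_i}$. It sends $a\in A_i$ to the measure giving mass $\nu(S_TV_T)$ to the copy of $a$ in each $D_T$. Put $\sigma_i=\tau_i\circ\rho_i$.

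We also choose finite sets $\cF_i\subset C(D_i)$, so that the following hold.
\begin{enumerate}[label=(\alph*)]
\item $Q_i\cF_i\subset\cF_{i+1}$. For each $l$, the functions $f\in C(D_l)$ with $Q_{l,i}f\in\cF_i$ for some $i$ are dense.
\item Each of the first $i$ terms of a fixed dense sequence in $\Aff(K)$ is within $2^{-i}$ of a function $p\mapsto\sigma_i(p)(f)$ with $f\in\cF_i$.
\item $|\sigma_{i+1}(p)(Q_if)-\sigma_i(p)(f)|\le2^{-i}$ for all $p\in K$ and $f\in\cF_i$.
\item For each $b\in D_{i+1}$ there is $p\in K$ with $|Q_if(b)-\sigma_i(p)(f)|\le2^{-i}$ for all $f\in\cF_i$.
\item In each tower of $\cT_{n_{i+1}}$, a set of children of total weight at most $2^{-i}$ is \emph{frozen}, meaning that their child maps are constant. For each $b\in D_i$, one of these constants has the type of $b$ and is within $1/i$ of $b$, and its descendants are within $1/i$ of those of $b$. On $B_T$, the other child maps are those inherited from $B$.
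\end{enumerate}

Suppose that stage $i$ is done. Choose $A_{i+1}$ and $\rho_{i+1}$ so close to the identity that composing with $\rho_{i+1}$ barely changes the functions $p\mapsto\sigma_i(p)(f)$, $f\in\cF_i$, and the first $i+1$ terms in (b). Now take $n_{i+1}$ large.

For $b\in B_T$, use the child maps inherited from $B$. By compactness, the weighted distribution of the children of $b$ is then as close as we like to the set $\{\mu_{n_i}:\mu\in K_0\}$. For $a\in A_{i+1}$, choose the children so that their weighted distribution is close to $\sigma_i(a)$. This is possible because the weights are small, and the types occur with almost the frequencies $\nu(S_TV_T)$ which $\sigma_i(a)$ assigns to them. Finally, overwrite a bounded number of children by a finite net of $D_i$, as in (e). Their total weight tends to $0$ as $n_{i+1}\to\infty$.

This gives (d) and (e). It also makes $\tau_{i+1}(p)(Q_if)$ close to $\sigma_i(p)(f)$ for $p\in K_0\cup A_{i+1}$, hence on the convex hull, and (c) follows. The functions $\mu\mapsto\mu_n(f)$ are dense in $\Aff(K_0)$, and a function on $D_{i+1}$ can be prescribed freely on $A_{i+1}$. So for large $n_{i+1}$ we can choose $\cF_{i+1}$ to satisfy (a) and (b). The first stage is chosen in the same way, subject only to (b).

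By (a) and (c), the formula $\Phi(p)_l(f)=\lim_i\sigma_i(p)(Q_{l,i}f)$ defines a continuous affine map $\Phi\colon K\to K(D)$, and
\[
|\Phi(p)_i(f)-\sigma_i(p)(f)|\le2^{1-i}\qquad(f\in\cF_i).
\]
By (b), $\Phi$ is injective. By (d) and convexity, for each $\mu\in K(D)$ and each $i$ there is $p\in K$ such that $\mu_i$ and $\Phi(p)_i$ differ by at most $3\cdot2^{-i}$ on $\cF_i$. With (a), this shows that the range of $\Phi$ is dense. So $\Phi$ is an affine homeomorphism.

\emph{Minimality.} Let $X$ be a minimal subset of $X(D)$. It is an extension of $Y$. By (e), every $(i+1)$-tile of every point of $X$ contains a good approximation of every block in $D_i$. Since the levels of $\cT_{n_i}$ have small diameter, we obtain the following.
\begin{enumerate}[label=($*$)]
\item For each neighbourhood $O$ of $X$ in $\Omega(D)$ there are a finite set $F\subset G$ and an index $i_0$ with this property. Suppose that $i\ge i_0$, that the $i$-tile of $y$ containing $e$ contains $F$, and that on this tile $x_i,\dots,x_1$ are given by a block of the right type and its descendants. Then $(y,(x_l))\in O$.
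\end{enumerate}
For any invariant measure on $X(D)$, the hypothesis of ($*$) holds with probability tending to $1$ as $i\to\infty$. So every such measure lives on $X$, and $M_G(X)\cong K(D)\cong K$ by Lemma \ref{measures}.

\emph{The upper bound for the mean dimension.} Let $r<\infty$ and let $\cU$ be a finite open cover of $X$. After refining it, we may assume that it depends only on $y$ and on the coordinates $x_l(g)$ with $l\le i$ and $g$ in a finite set $F_0$. Here $i\geq 2$ can be taken as large as we like. Then $\cU^F$ is determined by $y$ and the blocks on the $i$-tiles that meet $F_0F$. For F\o lner sets $F$, these tiles have total size $(1+o(1))|F|$. Now $\dim Y=0$, and $\dim D_T\le(r+12n_i2^{-n_i})|S_T|$. Hence $\lim\mathcal D(\cU^F)/|F|\le r+12n_i2^{-n_i}$, and so $\mdim X\le r$.

\emph{The lower bound.} Fix $l\geq 2$. Choose a finite open cover of $D_l$ none of whose members meets two opposite faces of the input cube of any $B_T$. Let $\cU$ be its pullback to $\Omega(D)$ under $x_l(e)$.

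Fix $i>l$. For each $T\in\cT_{n_i}$, take an open cover of $X$ of least order refining $\cU^{S_T}$. Extend it to a family of open subsets of $\Omega(D)$ which has the same order and still refines $\cU^{S_T}$. Each of these finitely many families covers one common neighbourhood $O$ of $X$. Let $F$ and $i_0$ be as in ($*$).

Call a descendant \emph{visible} if it is reached without passing through a frozen child. Take a tower $T'$ at a very high level of $D$. At least half of its weight lies on visible descendants at level $i$, and almost all of its weight lies on descendants $S_Tg$ with $Fg\subset S_{T'}$. Choose one with both properties, and let $T$ be its type. Let $q$ be the total number of inputs of the visible level $l$ descendants of $T$. Then
\[
q\ge(1-2^{1-l})\,|S_T|\min_{T''\in\cT_{n_l}}\frac{d(T'')}{|S_{T''}|}.
\]
These inputs are $q$ distinct inputs of $B_{T'}$. Vary them, keeping the other coordinates of the block fixed. Place the block on a tile of type $T'$, positioned so that the chosen descendant is $S_T$, and fill the rest of the configuration by constants. By ($*$) this defines a continuous map $[0,1]^q\to O$.

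The pullback of $\cU^{S_T}$ under this map has no member meeting two opposite faces of the cube. By Lebesgue's covering theorem, $\mathcal D(\cU^{S_T}|_X)\ge q$. Letting first $i$ and then $l$ tend to infinity gives $\mdim X\ge r$.
\end{proof}

We can now prove Theorem \ref{B} and the dynamical part of Theorem \ref{A}.

\begin{proof}[Proof of Theorem \ref{A}(i) and (ii)]
Take $B$ from Proposition \ref{zero} and put $K_0=K(B)$. Part (i) is then Proposition \ref{realize}, since extensions of $Y$ are free.

Let $E$ be Polish and not $\sigma$-compact. By Hurewicz's theorem, $E$ contains a closed copy of $\mathbb N^{\mathbb N}$. This in turn contains a closed copy of the zero-dimensional Polish space $\partial K_0$ \cite[Theorems 7.8 and 7.10]{Kech}. Proposition \ref{haydon} gives a simplex with face $K_0$ and boundary $E$, and part (i) applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
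The first assertion is Theorem \ref{criterion}, and the second was noted after Definition \ref{tame}. The third is Proposition \ref{haydon} with $K_0$ a point.
\end{proof}

\section{Crossed product $C^*$-algebras}

We use the following known results about minimal free actions. Part (i) is due to Naryshkin \cite{Nar}. In part (ii), the upper bound is due to Niu \cite{Niu}; see \cite{Nar} for this formulation. The lower bound is due to Elliott and Niu \cite{EN2}, building on \cite{OAI}. Part (iii) combines \cite{KS} and \cite{Kerr}.

\begin{theorem}\label{known}
\begin{enumerate}[label=(\roman*)]
\item The conjunction of the uniform Rokhlin property and dynamical comparison passes to extensions. It holds for all minimal free actions of abelian groups.
\item If $\alpha$ has both properties, then $\rc(C(X)\rtimes_rG)=\frac12\mdim X$.
\item If $\alpha$ has dynamical comparison and the small boundary property, then it is almost finite and $C(X)\rtimes_rG$ is $\mathcal Z$-stable.
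\end{enumerate}
\end{theorem}

Our crossed products satisfy the UCT \cite{Tu}, and for them $\mathcal Z$-stability is equivalent to finite nuclear dimension \cite{CETWW}. We call them \emph{classifiable} when these equivalent conditions hold. A classifiable crossed product has radius of comparison zero \cite{Ror}.

\begin{proof}[End of the proof of Theorem \ref{A}]
The action on $Y$ is almost finite, so it has the uniform Rokhlin property and dynamical comparison. The actions of Proposition \ref{realize} are extensions of it. By Theorem \ref{known}(i) and (ii), their crossed products have radius of comparison $r/2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
By Theorems \ref{criterion} and \ref{known}, a minimal free action of an abelian group has classifiable crossed product whenever $M_G(X)$ is tame. This covers the case that $E$ is $\sigma$-compact. If $E$ is not $\sigma$-compact, then Theorem \ref{A} with $r>0$ gives a crossed product which is not classifiable. This proves (i).

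For (ii), let $K$ be a tame simplex with boundary $E$. The $0$-system in which every $B_T$ is a point has a one-point simplex. So Proposition \ref{realize} realizes $K$ by a minimal free action, and the first sentence of this proof applies to every such action.
\end{proof}

We close with two special cases. Taking $E=\mathbb N^{\mathbb N}$ gives, for every countably infinite amenable group, a non-classifiable crossed product whose extreme traces form a zero-dimensional space. Its trace simplex has no Poulsen face, since the boundary of the Poulsen simplex is connected. Taking $E=\ell^2$ in Corollary \ref{C}(ii) gives a simplex which forces classifiability, although its boundary is homeomorphic to that of the Poulsen simplex.

\end{document}
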